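\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,geometry}
\usepackage[colorlinks=true,citecolor=red]{hyperref}
\allowdisplaybreaks
\newcommand{\R}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cN}{\mathcal N}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Ricci-flat bubbles and exponential blow-up]{Ricci-flat bubbles and exponential blow-up\\ for the Ricci flow in even dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the $U(m)$-invariant Ricci flow on the line bundle $\mathcal O(-m)$ over $\mathbb{CP}^{m-1}$, for monotone initial metrics with a cylindrical end. For every $m\geq2$, the flow develops a finite-time singularity modeled on Calabi's Ricci-flat ALE metric. This singularity is never isolated: the bubble sits at the vertex of a $\ZZ_m$-quotient of the Bryant soliton, which caps a shrinking cylinder. The case $m=2$ proves Appleton's conjecture on Eguchi--Hanson singularities. We also find the law governing the size of the bubble. The curvature always exceeds $\exp((T-t)^{-1+o(1)})$, and for exponential and power-law ends we compute its logarithm to leading order, including the constant.
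\end{abstract}

\subjclass[2020]{53E20, 35B44, 53C25}
\thanks{\textit{Keywords.} Ricci flow, Type II singularity, Eguchi--Hanson metric, Calabi metric, Bryant soliton, blow-up rate, barriers.}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A singularity of the Ricci flow $\partial_tg=-2\Ric$ at a finite time $T$ is of Type I if $(T-t)|\Rm|$ stays bounded, and of Type II otherwise. Type I singularities are modeled on shrinking solitons \cite{Naber,EMT}. Gu and Zhu \cite{GZ} proved that Type II singularities occur on spheres, and Angenent, Isenberg, and Knopf \cite{AIK2} constructed examples with the rates $(T-t)^{-2+2/k}$. On $\R^N$, Wu \cite{Wu} realized every exponent greater than or equal to two, with the Bryant soliton as the model; see also Di Giovanni \cite{DG}. Stolarski \cite{Sto} obtained arbitrarily large exponents on closed manifolds. All these rates are powers of $T-t$.

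From dimension four on, a blow-up limit can also be a Ricci-flat asymptotically locally Euclidean (ALE) space. Such bubbles appear at infinite time in the flows of Brendle--Kapouleas \cite{BK} and Deruelle--Ozuch \cite{DO}. Appleton \cite{App} discovered that the Eguchi--Hanson space can appear in finite time. Since a Ricci-flat model is static, it does not reveal what drives its collapse. This issue is close to the extension problem under bounded scalar curvature, which for closed manifolds was recently answered positively in dimension four \cite{OAI1} and negatively in high dimensions \cite{OAI2}.

\begin{center}
\itshape When a Ricci-flat bubble collapses in finite time, what must collapse with it,\\ and how fast does the curvature grow?
\end{center}

We answer both questions for Appleton's flows and for their analogues in all higher even dimensions.

Fix $m\geq2$, and put $n:=m-1$ and $N:=2m$. Let $M^N$ be the total space of $\mathcal O(-m)\to\mathbb{CP}^n$. Write the unit round metric of $S^{N-1}/\ZZ_m$ as $\omega^2+g_{FS}$, where $\omega$ is the Hopf connection form. We consider smooth metrics on $M$ of the form
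\begin{equation}\label{eq:metric}
g=ds^2+a^2\omega^2+b^2g_{FS},
\end{equation}
where $s$ is the distance to the zero section. Smoothness means that $a$ is odd in $s$ with $a_s(0)=m$, and that $b$ is even with $b(0)>0$. Calabi's Ricci-flat ALE metric \cite{Cal} is given, up to scaling, by
\begin{equation}\label{eq:calabi}
b_s=\frac ab=\sqrt{1-b^{-2m}},\qquad b\geq1.
\end{equation}
For $m=2$ it is the Eguchi--Hanson metric.

Let $\mathcal I_m$ be the class of complete metrics \eqref{eq:metric} of bounded curvature such that
\begin{equation}\label{eq:class}
a_s\geq0,\qquad 0\leq b_s\leq\frac ab\leq1,\qquad \sup_M b<+\infty.
\end{equation}
Throughout, $g(t)$, $t\in[0,T)$, is the maximal complete Ricci flow with $g(0)\in\mathcal I_m$ whose curvature is bounded on compact time intervals. We denote the size of the zero section and the scalar curvature along it by
\[
\eps(t):=b(0,t),\qquad \cR(t):=R(0,t).
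\]

The state of the art in dimension four is as follows.

\begin{theorem}[Appleton \cite{App}]\label{thm:app}
Let $m=2$. Then $T<+\infty$, the singularity is of Type II, and blow-ups at the zero section at scale $\eps$ converge to the Eguchi--Hanson space. At points where $b\to0$, the only possible limits at scale $b$ are the Eguchi--Hanson space, $\R^4/\ZZ_2$, the $\ZZ_2$-quotient of the Bryant soliton, and the shrinking cylinder $\R\times\mathbb{RP}^3$.
\end{theorem}

This leaves open the possibility that the singularity is isolated, so that only the first two limits occur; see the remark after Theorem 12.1 in the introduction of \cite{App}. Appleton conjectured that all four occur. Theorem~\ref{thm:app} also leaves the blow-up rate undetermined. For $m\geq3$, we know of no earlier proof that \eqref{eq:calabi} arises at a finite-time singularity.

\subsection{Four blow-up limits at three scales}

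We write $f\ll h$ if $f/h\to0$, $f\sim h$ if $f/h\to1$, and $f\asymp h$ if $f/h$ stays between two positive constants.

\begin{theorem}\label{thm:main}
Let $m\geq2$ and $g(0)\in\mathcal I_m$. Then $T<+\infty$, $\cR>0$ near $T$, and, as $t\to T$,
\begin{equation}\label{eq:scales}
\eps(t)\ll\cR(t)^{-1/2}\ll\sqrt{T-t},\qquad \sup_Mb^2\sim(2N-4)(T-t).
\end{equation}
Let $t_i\to T$, $x_i\in M$, and $r_i:=b(x_i,t_i)$. The flows $r_i^{-2}g(t_i+r_i^2t)$, $t\leq0$, based at $x_i$, subconverge to
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item Calabi's metric, if $r_i\asymp\eps(t_i)$;
\item the flat cone $\R^N/\ZZ_m$, if $\eps(t_i)\ll r_i\ll\cR(t_i)^{-1/2}$;
\item the $\ZZ_m$-quotient of the Bryant soliton, if $r_i\asymp\cR(t_i)^{-1/2}$;
\item the round shrinking cylinder $\R\times S^{N-1}/\ZZ_m$, if $r_i\gg\cR(t_i)^{-1/2}$.
\end{enumerate}
The convergence is smooth, away from the vertex in \textup{(ii)} and \textup{(iii)}. In particular, the whole manifold collapses at time $T$, and all four limits occur along every sequence $t_i\to T$.
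\end{theorem}

The case $m=2$ proves Appleton's conjecture. Our proof does not use Theorem~\ref{thm:app}.

\medskip
\noindent\textbf{The main obstacle.}
Compactness cannot distinguish an isolated collapse from one driven at a larger scale, because the bubble looks the same in both. One has to estimate the defect from \eqref{eq:calabi} across arbitrarily many dyadic scales, with the exact quadratic weight in $b$. Any loss in this weight gives a differential inequality that allows $\eps$ to vanish in finite time by itself.

\medskip
\noindent\textbf{The lifted system.}
We divide the two defects by weights that solve their linearized equations on the static bubble. The quotients satisfy a semilinear heat system in two more dimensions, whose reaction terms have bounded coefficients. The curvature of the bubble has disappeared from this system. Explicit barriers then carry information from the outer region to the zero section, uniformly in $\eps$; see Section~\ref{sec:strategy}.

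\subsection{The law of the bubble}

The second result shows that the bubble is contracted by the curvature of the cap around it.

\begin{theorem}\label{thm:law}
For every $g(0)\in\mathcal I_m$, as $t\to T$,
\begin{equation}\label{eq:law}
-\frac d{dt}\log\eps^2\sim\frac{\cR(t)}{N-1},\qquad
\log\sup_M|\Rm|\sim\frac1{N-1}\int_0^t\cR(\tau)\,d\tau.
\end{equation}
Moreover, for every $\delta>0$ and all $t$ sufficiently close to $T$,
\begin{equation}\label{eq:lower}
\cR(t)\geq(T-t)^{-2+\delta},\qquad \sup_M|\Rm|\geq\exp\bigl((T-t)^{-1+\delta}\bigr).
\end{equation}
\end{theorem}

For $N=4$, the constant $1/3$ agrees with the evolution law that Deruelle and Ozuch \cite{DO} found for bubbles on ancient spherical orbifolds. There $R\sim2/|t|$ and $\eps^2\asymp|t|^{2/3}$.

\subsection{Exact exponential rates}

The rate itself is selected by the end of the initial metric.

\begin{theorem}\label{thm:rate}
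Let $g(0)\in\mathcal I_m$ and $b_*:=\sup b(\cdot,0)$. Suppose that at $t=0$ one has $a=b<b_*$ for large $s$, and that
\begin{equation}\label{eq:tail}
\lim_{s\to+\infty}\frac{(b^2)_s}{(b_*^2-b^2)^\theta}=\kappa
\end{equation}
for some $\theta\geq1$ and $\kappa>0$. Then $T=b_*^2/(2N-4)$ and, with $c_*:=\kappa^{-2}(2N-4)^{2-2\theta}$,
\[
\cR(t)\sim\frac{c_*}{(T-t)^{2\theta}},\qquad
\log\sup_M|\Rm|\sim\frac{c_*}{(N-1)(2\theta-1)(T-t)^{2\theta-1}}.
\]
\end{theorem}

\begin{remark}
Every pair $(\theta,\kappa)$ occurs. Keep $b=1$ while $a$ increases from $0$ to $1$, and then let $a=b$ increase slowly, ending with $b_*^2-b^2=e^{-\kappa s}$ or $((\theta-1)\kappa s)^{-1/(\theta-1)}$. In dimension four, the first choice gives
\[
\sup_M|\Rm|=\exp\Bigl(\frac{1+o(1)}{3\kappa^2(T-t)}\Bigr).
\]
The case $\theta=1$ shows that the exponents $-2$ and $-1$ in \eqref{eq:lower} are optimal. The exponent $2\theta$ of the cap matches Wu's solutions on $\R^N$ \cite{Wu}.
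\end{remark}

\noindent\textbf{Organization of the paper.}
Section~\ref{sec:strategy} presents the lifted system and its barrier. Section~\ref{sec:outer} identifies the limits at scales much larger than the bubble. Theorems~\ref{thm:main}, \ref{thm:law}, and \ref{thm:rate} are proved in Sections~\ref{sec:main}, \ref{sec:law}, and \ref{sec:rate}. Appendix~\ref{app:eq} contains the evolution equations and the a priori bounds. Appendix~\ref{app:known} states the known results on ancient solutions that we use.

\section{The lifted system and the barrier strategy}\label{sec:strategy}

Time derivatives are taken at a fixed point of $M$, and constants may depend on $g(0)$. Set
\[
p:=a_s,\qquad q:=b_s,\qquad Q:=a/b,\qquad P:=1-Q^2,\qquad \sigma:=q/Q.
\]

\noindent\textbf{The two defects.}
The functions
\[
X:=m-nQ^2-p,\qquad Y:=Q-q
\]
vanish identically exactly when $g$ is homothetic to \eqref{eq:calabi}. For $m=2$ they were introduced, with the opposite sign, by Appleton \cite{App}, to whom the class \eqref{eq:class} is also due. We work with
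\[
W:=\frac X{a^2},\qquad Z:=\frac Y{ab},\qquad F:=|W|+|Z|,\qquad K(t):=\sup_MF(\cdot,t).
\]
Both $W$ and $Z$ are smooth even functions of $s$, and they scale like curvature. Let
\[
\Box:=\partial_t-\partial_s^2-\Bigl(\frac{3p}a+\frac{2nq}b\Bigr)\partial_s .
\]
Near the zero section this behaves like the radial heat operator of $\R^4$. On the flat cone it is the radial heat operator of $\R^{N+2}$. In Appendix~\ref{app:eq} we derive
\begin{equation}\label{eq:system}
\begin{aligned}
\Box W&=2n(p+2Q^2)Z^2,\\
\Box Z&=Z\bigl(4Q^2W+(6n-4)Q^2Z-2na^2Z^2\bigr),
\end{aligned}
\end{equation}
together with the identities
\begin{gather}
\frac d{dt}\log\eps^2=-4mZ(0,t),\qquad \cR=4m(W+2nZ)(0,t),\label{eq:bolt}\\
\partial_ts=-a(W+2nZ)-\int_0^s(pW+2nQqZ)\,ds,\label{eq:dist}\\
-\Box b^2=4p\sigma+4q^2+4m-4Q^2.\label{eq:boxb}
\end{gather}
The following bounds are proved there as well.

\begin{proposition}\label{prop:apriori}
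One has $T<+\infty$, and the following statements hold.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=2.4em]
\item $0\leq q\leq Q\leq1$, $0\leq p\leq C$, $b\leq C$, and $F\leq Cb^{-2}$. Moreover, $p>0$ for $t>0$.
\item There is $Q_0>0$ such that $Q\geq Q_0$ wherever $s\geq\eps$, and hence wherever $b\geq2\eps$.
\item $|\nabla^j\Rm|\leq C_jb^{-2-j}$ for $t\geq T/2$. Moreover, $|\partial_tb^2|\leq C$, $\sup_M|\Rm|\asymp\eps^{-2}$, and $\eps$ decreases to $0$ as $t\to T$.
\end{enumerate}
\end{proposition}

\noindent\textbf{The defects must blow up.}
Since $0\leq a^2Z\leq1$, system \eqref{eq:system} gives
\begin{equation}\label{eq:quad}
|\Box W|+|\Box Z|\leq C_0F^2.
\end{equation}
The function $K$ is continuous on $(0,T)$, and the maximum principle yields
\begin{equation}\label{eq:ode}
K(t_2)^{-1}\geq K(t_1)^{-1}-C_0(t_2-t_1),\qquad t_1<t_2.
\end{equation}
Since $\eps\to0$, identity \eqref{eq:bolt} shows that $K$ is unbounded. Therefore
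\begin{equation}\label{eq:Klower}
K(t)\geq\frac1{C_0(T-t)}.
\end{equation}

\noindent\textbf{A barrier that ignores the bubble.}
For $t\geq t_1$, put $\psi:=b^2+t-t_1$. From \eqref{eq:boxb} and $\psi_s^2\leq4q^2\psi$ we obtain, for $\alpha>0$,
\begin{equation}\label{eq:psi}
\Box\psi^{-\alpha}\geq\alpha\,(4p\sigma+3-4\alpha)\,\psi^{-\alpha-1}.
\end{equation}

\begin{lemma}\label{lem:barrier}
Let $\delta_0:=\min\{1/8,1/(2C_0)\}$ and $0<r^2\leq t_0<T$. If $b^2F\leq\delta_0$ on $\{b\leq r,\ t_0-r^2\leq t\leq t_0\}$, then $K(t_0)\leq Cr^{-2}$.
\end{lemma}

\begin{proof}
On this region, $p\geq1-\delta_0$ and $\sigma=1-b^2Z\geq1-\delta_0$. Thus $4p\sigma\geq3$, and the region is compact by Proposition~\ref{prop:apriori}(b). Take $t_1=t_0-r^2$ and $\overline F:=3\delta_0/\psi$. By \eqref{eq:psi},
\[
\Box\overline F\geq6\delta_0\psi^{-2}>C_0\overline F^2 .
\]
On the parabolic boundary $\psi\leq2b^2$, so $F<\overline F$ there. By \eqref{eq:quad}, the function $F=\max\{Z+W,Z-W\}$ cannot have a first contact with $\overline F$. Hence $F(\cdot,t_0)\leq3\delta_0r^{-2}$ on $\{b\leq r\}$. Elsewhere we use $F\leq Cb^{-2}$.
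\end{proof}

Lemma~\ref{lem:barrier} and \eqref{eq:Klower} show that the nearly Ricci-flat region cannot extend beyond $b\approx\sqrt{T-t}$. This is analogous to the absence of finite-time bubbling for the equivariant Yang--Mills flow in dimension four \cite{GS}. The proof of Theorem~\ref{thm:main} then has three steps.
\begin{itemize}[leftmargin=3.6em]
\item[\textit{Step 1.}] Exclude Type I behavior, so that $\eps^2K\to0$ along a sequence of times.
\item[\textit{Step 2.}] Show that $\eps^2K$ cannot grow back. At scale $K^{-1/2}$ the flow would be a steady soliton, on which $K$ is constant while $\eps$ decays exponentially.
\item[\textit{Step 3.}] Use the barrier to locate a Bryant cap at every late time, and show that such a cap forces the whole end to collapse.
\end{itemize}

\section{Limits far from the bubble}\label{sec:outer}

Rescaling by $r_i$ at time $t_i$ means passing to $r_i^{-2}g(t_i+r_i^2t)$. We keep the same letters for rescaled quantities and pass to subsequences freely. In this section the scales satisfy
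\begin{equation}\label{eq:remote}
r_i\to0,\qquad \eps(t_i-\tau r_i^2)/r_i\to0\quad\text{for every }\tau\geq0.
\end{equation}

Call a sequence $(x_i,t_i)$ \emph{remote} if \eqref{eq:remote} holds with $r_i=b(x_i,t_i)$. Use arclength from $x_i$ at time $t_i$ as a coordinate. By Proposition~\ref{prop:apriori}, the rescaled flows subconverge smoothly on a fixed rectangle $(-c,c)\times(-c,0]$, where $1/2\leq b\leq2$ and $Q\geq Q_0$. We call the result a \emph{local limit}. Each of its points is again the limit of a remote sequence.

\begin{lemma}\label{lem:round}
Every local limit satisfies $a\equiv b$ and $H:=bq_s\leq0$. Moreover, $H<0$ wherever $0<q<1$.
\end{lemma}

\begin{proof}
We use the extremal-limit argument of \cite{App}. By a diagonal choice, some remote sequence attains the smallest possible limiting value of $Q$. In its local limit, $\log Q$ has a minimum at the base point. Equation \eqref{eq:logs} then gives $P\leq0$ there. Hence $Q\equiv1$ in every local limit.

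When $a=b$, differentiating the equation for $q$ in \eqref{eq:L2} gives
\[
b^2\Bigl(H_t-H_{ss}-(N-5)\frac qbH_s\Bigr)=-2H^2-4(N-3)q^2H-2(N-2)q^2(1-q^2).
\]
The left side is nonnegative at a maximum. Choosing a remote sequence that maximizes the limiting value of $H$, we obtain $H\leq0$ in every local limit. A zero of $H$ is then a maximum, so $q^2(1-q^2)=0$ there.
\end{proof}

\begin{lemma}\label{lem:tip}
Assume \eqref{eq:remote}, and suppose that the rescaled functions $K$ are uniformly bounded on compact subsets of $(-\tau_*,0]$, where $0<\tau_*\leq+\infty$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item On $\{s>0\}$, the rescaled flows subconverge smoothly to the $\ZZ_m$-quotient of a smooth complete rotationally symmetric flow on $\R^N\times(-\tau_*,0]$. Its curvature operator is nonnegative and is bounded on compact time intervals.
\item Both $W$ and $Z$ converge to $(1-q)/b^2$ locally uniformly, up to and including $s=0$.
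\item If $\tau_*=+\infty$, the limit is flat or is the Bryant soliton. The rescaled functions $K$ converge to a constant, which vanishes only in the flat case.
\end{enumerate}
\end{lemma}

\begin{proof}
\textit{Step 1. The limit and its vertex.}
Fix a compact time interval, on which $F\leq C$ after rescaling. By \eqref{eq:dist}, $|\partial_ts|\leq Cs$. Also $q=Q(1-b^2Z)\geq Q_0/2$ when $s\geq\eps$ and $b$ is small. Since $\eps\to0$, we get $c\min\{s,1\}\leq b\leq s$ in the limit. Thus all points with $s>0$ come from remote sequences, and Lemma~\ref{lem:round} applies. In the limit, $a=b$, $W=Z$, and
\begin{equation}\label{eq:roundlimit}
b_s=1-b^2Z,\qquad \partial_ts=-(N-1)\Bigl(bZ+\int_0^sqZ\,ds\Bigr).
\end{equation}

In the coordinates $(s,t)$, the second equation of \eqref{eq:system} is a radial semilinear heat equation on $\R^{N+2}\setminus\{0\}$ with the additional drift $(N+1)(q/b-1/s)-\partial_ts$. By \eqref{eq:roundlimit}, this drift is $s$ times a function as regular as $Z$. Since $Z$ is bounded, the origin is removable, and parabolic bootstrapping makes $Z$ smooth there. Hence $b$ is smooth and odd in $s$ with $b_s(0)=1$, and the flow lifts smoothly to $\R^N$. The eigenvalues of its curvature operator are $-q_s/b$ and $(1-q^2)/b^2$. They are nonnegative, and $O(b^{-2})$ away from the vertex. This proves (i).

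\smallskip
\noindent\textit{Step 2. Convergence on the bubble.}
Fix $t_0$, and let $z_0$ be the value of the limiting $Z$ at the vertex at time $t_0$. Given $\eta>0$, take $r$ small and then $i$ large. Then $|Z-z_0|+|W-z_0|\leq\eta$ on $\{b=r,\ t_0-r\leq t\leq t_0\}$. By \eqref{eq:boxb}, $\Box b^2\leq-4$, while $W$, $Z$, $\Box W$, and $\Box Z$ are bounded. The maximum principle on $\{b\leq r,\ t_0-r\leq t\leq t_0\}$ therefore bounds $|Z-z_0|$ and $|W-z_0|$ by
\[
\eta+C(r^2-b^2)+Ce^{-(t-t_0+r)/r^2}\Bigl(2-\frac{b^2}{r^2}\Bigr).
\]
At $t=t_0$ this is at most $\eta+Cr^2+2Ce^{-1/r}$. The choices are locally uniform in $t_0$, which proves (ii).

\smallskip
\noindent\textit{Step 3. The ancient case.}
Let $\tau_*=+\infty$, and suppose that the limit is not flat. The weak and strong maximum principles give $Z>0$ and $q>0$ everywhere. By Lemma~\ref{lem:round}, the curvature operator is positive. It is bounded by Theorem~\ref{thm:known}(ii).

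The limit is also noncollapsed at all scales. Indeed, if $|\Rm|\leq r^{-2}$ on a ball of radius $r$, then $q\geq1/2$ wherever $b\leq cr$ in that ball. Moving outward from the center by $r/2$, we reach a point with $b\geq c'r$. As $q\leq1$, the ball has volume at least $c''r^N$. By Theorem~\ref{thm:known}(iii), the limit is the Bryant soliton.

Both possible limits are steady and have $b\to+\infty$ as $s\to+\infty$. The assertion on $K$ follows from (ii), the bound $F\leq Cb^{-2}$, and the monotonicity of $b$ in $s$.
\end{proof}

\section{The Bryant cap and the proof of Theorem \ref{thm:main}}\label{sec:main}

Set $\xi(t):=\eps(t)^2K(t)$. If we rescale by $\eps(t_i)$ at times $t_i\to T$, then $b\geq1$ for $t\leq0$, because $\eps$ is nonincreasing. By Proposition~\ref{prop:apriori}(c), a subsequence converges smoothly on $M\times(-\infty,0]$ to a flow of the form \eqref{eq:metric} with bounded curvature. It inherits all our scale-invariant inequalities.

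\subsection{Formation of the bubble}

\begin{lemma}\label{lem:liminf}
One has $\liminf_{t\to T}\xi(t)=0$.
\end{lemma}

\begin{proof}
\textit{Step 1. Exclusion of shrinking solitons.}
This step adapts \cite[Theorem 6.1]{App}. Suppose that $\eps^2Z(0,t)\geq c>0$ near $T$. By \eqref{eq:bolt}, $\eps^2\asymp T-t$, so the flow is of Type I. Theorem~\ref{thm:known}(i) gives a limit metric \eqref{eq:metric} on $M$ with $\Ric+\nabla^2f=g/2$ and $Z(0)>0$. By averaging, we may take $f=f(s)$. On this soliton, $\partial_t$ acts on scale-invariant quantities as $f_s\partial_s$. Moreover,
\[
f_{ss}=\frac12+\frac{p_s}a+\frac{2nq_s}b\geq\frac12+\Bigl(\frac pa+\frac{2nq}b\Bigr)_s,
\]
so $f_s\geq s/2-C$ for $s\geq1$.

By \eqref{eq:logs}, the function $ab^{2n}e^{-f}(\log Q)_s$ is nonincreasing. It tends to zero at infinity, so $Q_s\geq0$, that is, $p\geq Qq$. Put $y:=1-\sigma=b^2Z\in[0,1]$ and $\nu:=a^3b^{2n-4}e^{-f}$. Equation \eqref{eq:sigma} becomes
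\[
(\nu y_s)_s=\frac{\nu}{b^2}(1+\sigma)\bigl(4p+(2n-4)Qq\bigr)y\geq\frac{2\nu py}{b^2}.
\]
Since $\nu(0)=0$, $p(0)=m$, and $y(0)>0$, we get $\nu y_s\geq c>0$ for $s\geq1$. But $\nu\to0$ at infinity, so $y$ is unbounded. This is a contradiction.

\smallskip
\noindent\textit{Step 2. Identification of the limit.}
We may thus choose $t_i\to T$ with $\eps(t_i)^2Z(0,t_i)\to0$. In the limit at scale $\eps(t_i)$, the strong maximum principle gives $Z\equiv0$. Then $\Box W=0$ and $|W|\leq Cb^{-2}\leq Cb^{-1}$. By \eqref{eq:psi} with $\alpha=1/2$,
\[
|W|\leq C(b^2+t-t_1)^{-1/2}\qquad\text{for }t\geq t_1.
\]
Letting $t_1\to-\infty$ gives $W\equiv0$. The limit is therefore Calabi's metric, on which $b$ is unbounded. Together with $F\leq Cb^{-2}$, this gives $\xi(t_i)\to0$.
\end{proof}

\subsection{Persistence of the bubble}

\begin{proposition}\label{prop:xi}
One has $\xi(t)\to0$ as $t\to T$.
\end{proposition}

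\begin{proof}
Otherwise, Lemma~\ref{lem:liminf} provides $\eta_i\to0$ and times $t_i'<t_i$ tending to $T$ such that
\[
\xi(t_i')\leq\eta_i^2,\qquad \xi\leq\eta_i\ \text{ on }[t_i',t_i],\qquad \xi(t_i)=\eta_i.
\]
Since $\eps$ is nonincreasing, $K\leq K(t_i)$ on $[t_i',t_i]$ and $K(t_i')\leq\eta_iK(t_i)$. Let $r_i:=K(t_i)^{-1/2}$. Then $r_i\to0$ by \eqref{eq:Klower}, and $(t_i-t_i')/r_i^2\to+\infty$ by \eqref{eq:ode}. For fixed $\tau$ and large $i$, \eqref{eq:bolt} gives $\eps(t_i-\tau r_i^2)^2\leq e^{4m\tau}\eta_ir_i^2$.

Hence Lemma~\ref{lem:tip} applies with $\tau_*=+\infty$. The rescaled functions $K$ tend to $1$, so the limit is the Bryant soliton. Let $z_0>0$ be the value of $Z$ at its vertex. By Lemma~\ref{lem:tip}(ii) and \eqref{eq:bolt},
\[
\xi(t_i-r_i^2)/\xi(t_i)\longrightarrow e^{4mz_0}>1.
\]
This contradicts $\xi\leq\eta_i$ on $[t_i',t_i]$.
\end{proof}

It follows that every limit at scale $\eps$ is Calabi's metric, and that $(\eps^2)'\to0$. In particular, every sequence with $b\to0$ and $b/\eps\to+\infty$ is remote. Lemma~\ref{lem:round} therefore has the following consequence.

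\begin{corollary}\label{cor:annulus}
For every $\delta\in(0,1/2)$ there are $A,r_0,c>0$ such that, on $\{A\eps\leq b\leq r_0\}$, one has $P+|p-q|\leq\delta$, and $bq_s\leq-c$ wherever $\delta\leq q\leq1-\delta$.
\end{corollary}

\subsection{The cap at every late time}

Fix $\delta$ so small that $P+|p-q|\leq\delta$ and $q\geq1-\delta$ imply $b^2F\leq\delta_0$. Take $A,r_0$ from Corollary~\ref{cor:annulus}, with $A$ so large that $q>1-\delta/2$ on the part $b\geq A$ of \eqref{eq:calabi}. For $t$ near $T$, we then have $q>1-\delta$ at $b=A\eps$, and $b^2F\leq A^2\xi\leq\delta_0$ on $\{b\leq A\eps\}$.

In $\{A\eps\leq b\leq r_0\}$, the function $q$ can cross the level $1-\delta$ only downward, and hence at most once. Let $\rho(t)$ be the value of $b$ at the crossing, and put $\rho(t):=r_0$ if there is none. Then $\rho/\eps\to+\infty$, and $b^2F\leq\delta_0$ on $\{b\leq\rho\}$. Where $\rho<r_0$, the implicit function theorem gives
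\begin{equation}\label{eq:rhodot}
\rho'=b_t-q\,q_t/q_s=O(1/\rho).
\end{equation}
Thus $\rho^2$ is Lipschitz near $T$. We can therefore apply Lemma~\ref{lem:barrier} with $r=\min\{c\rho(t),r_1\}$, for small fixed $c,r_1>0$. Together with \eqref{eq:Klower}, it gives, near $T$,
\begin{equation}\label{eq:Krho}
\frac1{C_0(T-t)}\leq K(t)\leq\frac C{\rho(t)^2}.
\end{equation}
In particular, $\rho\to0$.

Next apply Corollary~\ref{cor:annulus} with any $\eta\in(0,\delta)$ in place of $\delta$. Beyond the crossing, $dq/d\log b\leq-c(\eta)$ until $q$ reaches $\eta$, and $q$ cannot return above $\eta$. Hence, for $t$ near $T$,
\begin{equation}\label{eq:qsmall}
q\leq\eta\qquad\text{on }\{C(\eta)\rho\leq b\leq r_0(\eta)\}.
\end{equation}

\begin{proposition}\label{prop:cap}
For every sequence $t_i\to T$, the flows rescaled by $\rho(t_i)$ converge to the quotient of the Bryant soliton, in the sense of Lemma~\ref{lem:tip}. Consequently,
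\begin{equation}\label{eq:cap}
\cR\asymp\rho^{-2},\qquad 4mZ(0,t)\sim\frac{\cR}{N-1},\qquad (\rho^2)'\to0,\qquad \rho^2\ll T-t.
\end{equation}
\end{proposition}

\begin{proof}
Condition \eqref{eq:remote} holds because $\rho/\eps\to+\infty$ and $(\eps^2)'\to0$. The rescaled functions $\rho^2$ subconverge to a Lipschitz function $h\geq0$ on $(-\infty,0]$ with $h(0)=1$. Let $(-\tau_*,0]$ be the maximal interval on which $h>0$. By \eqref{eq:Krho}, Lemma~\ref{lem:tip} applies on this interval. The limit is not flat, since $q=1-\delta$ where $b^2=h$.

We show that $\tau_*=+\infty$, following the backward extension argument in \cite[\S12.1]{Per}. Suppose that $\tau_*$ is finite. Theorem~\ref{thm:known}(ii) gives $R\leq C/(t+\tau_*)$. Since $R\geq c/h$ where $b^2=h$, we get $h\geq c(t+\tau_*)$. Inserting $Z\leq\min\{C/h,b^{-2}\}$ into \eqref{eq:roundlimit} gives
\[
|\partial_ts|\leq Ch^{-1/2}\leq C(t+\tau_*)^{-1/2}.
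\]
Hence a point $x$ with $b(x,0)=1$ stays within a bounded distance $D$ of the vertex. Since $\Ric\geq0$, we also have $b(x,t)\geq1$ for $t\leq0$. By \eqref{eq:qsmall},
\[
1\leq b(x,t)\leq C(\eta)\sqrt{h(t)}+\eta D.
\]
Taking $\eta<1/D$ and letting $t\to-\tau_*$ gives a contradiction.

The limit is therefore the Bryant soliton. It is normalized by $q=1-\delta$ at $b=1$, so it does not depend on the subsequence. The first two relations in \eqref{eq:cap} follow from Lemma~\ref{lem:tip}(ii) and \eqref{eq:bolt}. The third follows from \eqref{eq:rhodot} and steadiness, and the fourth follows by integration.
\end{proof}

\subsection{Collapse of the whole manifold}

We introduce the volume radius of the orbits and its slope,
\[
v:=(ab^{2n})^{1/(N-1)},\qquad u:=v_s=\frac v{N-1}\Bigl(\frac pa+\frac{2nq}b\Bigr).
\]
Note that $u>0$ for $s,t>0$, and that $v=b$ and $u=q$ in all limits with $a=b$.

\begin{proposition}\label{prop:global}
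One has $\sup_Mb\to0$ as $t\to T$.
\end{proposition}

\begin{proof}
Since $|\partial_tb^2|\leq C$, the function $b$ converges uniformly to a continuous, radially nondecreasing function $b_T$ that vanishes on the zero section. On $\{b_T>0\}$, the flow extends smoothly to $t=T$. Suppose that $b_T\not\equiv0$. Then we can choose $x_1$ with $q(x_1,T)>0$ and with $b_T(x_1)>0$ as small as we wish.

Consider the region between the orbit $b=\rho(t)$ and the orbit of $x_1$, for $T_0\leq t<T$ with $T_0$ close to $T$. By Corollary~\ref{cor:annulus}, $P$ is small there. On the parabolic boundary, $u$ has a positive lower bound. In equation \eqref{eq:u}, the last term is positive when $u$ and $P$ are small, so $u$ cannot have a small interior minimum. Hence $u\geq c>0$ throughout the region.

On the other hand, $u$ at $b=\Lambda\rho$ converges to the slope $q$ of the Bryant soliton at $b=\Lambda$. This is less than $c$ for large $\Lambda$, a contradiction.
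\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

By Proposition~\ref{prop:global}, the restrictions $b\leq r_0$ in Corollary~\ref{cor:annulus} and \eqref{eq:qsmall} are void near $T$. In particular, $P\to0$ uniformly on $\{b\geq\rho\}$. Equation \eqref{eq:vinf} then gives $\sup b^2\sim4n(T-t)$. With \eqref{eq:cap} and $\rho/\eps\to+\infty$, this proves \eqref{eq:scales}.

Case (i) follows from Proposition~\ref{prop:xi}, and case (iii) is Proposition~\ref{prop:cap}. In case (ii), estimate \eqref{eq:Krho} and the Lipschitz bound on $\rho^2$ show that the rescaled functions $K$ tend to zero. Lemma~\ref{lem:tip} then gives the flat cone.

In case (iv), $(\rho^2)'\to0$ implies $\rho(t_i-\tau r_i^2)\ll r_i$ for every $\tau$. At these times, $q\to0$ and $Q\to1$ wherever $b\geq cr_i$. All the corresponding local limits are round cylinders with $\partial_tb^2=-4n$, and they fit together into the complete ancient cylinder.

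Finally, $b(\cdot,t)$ takes every value in $[\eps,\sup b)$. By \eqref{eq:scales}, each of the four cases occurs. \qed

\section{The neck estimate and the law of the bubble}\label{sec:law}

The cap moves into the neck at a speed determined by the slope of the neck. To measure this slope, let $v_\infty(t):=\lim_{s\to\infty}v$ and
\[
U:=v_\infty^2-v^2,\qquad G:=-U_s=2uv,\qquad \Pi:=G/U,\qquad \chi:=G_s/G.
\]
With $\cD:=\partial_t-\partial_s^2$, the equations of Section~\ref{app:neck} give
\begin{equation}\label{eq:neck}
\begin{gathered}
\cD\log v=\frac{-2n+O(u^2+P)}{v^2},\qquad
\cD\log G=\chi^2+(N-5)\frac uv\chi+\frac{O(u^2+P)}{v^2},\\
\cD\log U=\Pi^2+\frac{\cD U}U,\qquad \cD U=-2(N-3)u^2+2(\mu-\mu_\infty).
\end{gathered}
\end{equation}
Here $\mu=2n+O(P^2)$, $|\mu_s|\leq CPu/v$, and $\mu_\infty:=\lim_{s\to\infty}\mu$.

We work on neck regions
\[
\cN:=\{T_0\leq t<T,\ b\geq\Lambda\rho(t)\}.
\]
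\emph{Shrinking $\cN$} means increasing $\Lambda$ and then $T_0$. Given $\eta>0$, we can shrink $\cN$ so that $u+P\leq\eta$ on $\cN$, by Corollary~\ref{cor:annulus} and \eqref{eq:qsmall}. By Proposition~\ref{prop:cap} and \eqref{eq:bryant}, we can also arrange that
\begin{equation}\label{eq:edge}
|\chi|\leq\frac{u^2}v,\qquad \bigl|G\sqrt{\cR}-4n\bigr|\leq\eta\qquad\text{on the inner boundary }b=\Lambda\rho.
\end{equation}
On this boundary, as $t\to T$, the slope $u$ tends to a positive constant, $G\asymp v\asymp\rho$, and $U\sim4n(T-t)$. In particular, $v\Pi\to0$ there.

\begin{lemma}\label{lem:crude}
For every $\alpha\in(0,1)$, one has $G\leq CU^{1-\alpha}v^{-\alpha}$ on some neck region.
\end{lemma}

\begin{proof}
Let $\Phi:=\log G+\alpha\log v-(1-\alpha)\log U$, so that
\[
\Phi_s=\chi+\alpha u/v+(1-\alpha)\Pi.
\]
On a compact time interval, all $s$-derivatives of $U$ are bounded on $\cN$, and $U$ decreases to zero uniformly as $s\to\infty$. The Landau--Kolmogorov inequality on $[s,+\infty)$ gives $G\leq CU^{1-\alpha/2}$. Hence $\Phi\to-\infty$ at spatial infinity. If $\eta<\alpha$, then \eqref{eq:edge} gives $\Phi_s>0$ on the inner boundary, so no maximum lies there.

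At a point where $\Phi_s=0$, we use $u^2/U=u\Pi/(2v)$ and
\[
|\mu-\mu_\infty|\leq C\eta\log(v_\infty/v)\leq C\eta U/v^2.
\]
Then \eqref{eq:neck} gives
\[
\cD\Phi\leq-\alpha(1-\alpha)\Pi^2+C\eta\frac\Pi v+\frac{C\eta-2n\alpha}{v^2}.
\]
This is negative when $\eta$ is small. Therefore $\Phi$ is bounded by its supremum at time $T_0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:law}]
The first relation in \eqref{eq:law} follows from \eqref{eq:bolt} and \eqref{eq:cap}. The second follows by integration, since $\sup|\Rm|\asymp\eps^{-2}\to+\infty$. On the inner boundary, Lemma~\ref{lem:crude} gives $\rho^{1+\alpha}\leq C(T-t)^{1-\alpha}$. As $\alpha$ is arbitrary and $\cR\asymp\rho^{-2}$, the first bound in \eqref{eq:lower} follows. The second is then a consequence of \eqref{eq:law}.
\end{proof}

\section{Exact exponential rates}\label{sec:rate}

We prove that the ratio $G/U^\theta$ is carried from spatial infinity to the cap with a vanishing relative error.

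\begin{proof}[Proof of Theorem~\ref{thm:rate}]
Put $\phi:=-\log Q$, so that $0\leq P\leq2\phi$.

\smallskip
\noindent\textit{Step 1. Persistence of the end.}
We claim that, uniformly on each interval $[0,t_1]\subset[0,T)$,
\begin{equation}\label{eq:infty}
G/U^\theta\to\kappa\quad\text{and}\quad\phi/u\to0\qquad\text{at spatial infinity.}
\end{equation}
Let $x$ be the initial arclength, and write $ds=\lambda\,dx$, so that $\partial_t\log\lambda=a_{ss}/a+2nb_{ss}/b$. On $\{x\geq1\}$, the second derivatives of $a,b$ are bounded, and the third derivatives are $O(t^{-1/2})$ by Shi's estimates \cite{Shi}. For $t>0$ they tend to zero at infinity. By dominated convergence, $\lambda\to1$ and $\lambda_x\to0$ as $x\to\infty$, uniformly on $[0,t_1]$. Also $u\to0$ uniformly.

By \eqref{eq:logs}, $(\partial_t-\Delta)\phi\leq0$, and $\phi$ vanishes initially for large $x$. Exponential barriers give $\phi\leq C_je^{-jx}$ on $\{x\geq1\}$ for every $j$. In particular, $\mu_\infty=2n$, so $T=b_*^2/(4n)$ by \eqref{eq:vinf} and Proposition~\ref{prop:global}.

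Let $\kappa':=\kappa$ if $\theta=1$, and $\kappa':=0$ otherwise. By \eqref{eq:tail}, $\Pi(x,0)\to\kappa'$. Hence $G_0:=G(\cdot,0)$ satisfies
\[
G_0(x+y)/G_0(x)\to e^{-\kappa'y}\qquad\text{as }x\to\infty,
\]
locally uniformly in $y$. This quotient is at most $Ce^{C|y|}$ when $x$ and $x+y$ exceed a fixed $x_0$. In particular, $G_0\geq ce^{-Cx}$ there.

By \eqref{eq:neck}, $G$ solves a linear homogeneous parabolic equation whose coefficients tend to those of $\partial_t-\partial_x^2$ as $x\to\infty$. Comparison with $Ce^{C't}\cosh(Cy)$ on $\{x+y\geq x_0\}$ bounds the functions $G(x+y,t)/G_0(x)$. By parabolic compactness and uniqueness for the heat equation, they converge locally uniformly to $e^{-\kappa'y+\kappa'^2t}$. Thus $G/G_0\to e^{\kappa'^2t}$. Integrating from infinity gives the same limit for $U/U(\cdot,0)$. Since $(\theta-1)\kappa'=0$, the claim follows.

\smallskip
\noindent\textit{Step 2. The anisotropy is controlled by the slope.}
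Let $\cD':=\cD-(N-3)(u/v)\partial_s$. After shrinking $\cN$, equations \eqref{eq:u} and \eqref{eq:logs} and the bound $|\phi_s|\leq(N-1)u/v$ give
\[
\cD'\phi\leq2(N-1)\frac{u^2}{v^2}<\frac u{v^2}\leq\cD'u.
\]
Choose $C_1\geq1$ such that $\phi\leq C_1u$ on the inner boundary and at time $T_0$. This is possible by \eqref{eq:infty}. The maximum principle gives $P\leq2C_1u$ on $\cN$. From \eqref{eq:neck} and \eqref{eq:u} we now obtain
\begin{equation}\label{eq:sharp}
\begin{gathered}
\cD\log G=\chi^2+O\Bigl(\frac{u|\chi|}v+\frac u{v^2}\Bigr),\qquad \frac{\cD U}U=O\Bigl(\frac{u\Pi}v\Bigr),\\
\cD u=\frac{2nu}{v^2}+u\,O\Bigl(\frac{u|\chi|}v+\frac u{v^2}\Bigr).
\end{gathered}
\end{equation}
The constants here do not change when $\cN$ is shrunk further. We also assume that Lemma~\ref{lem:crude} holds on $\cN$ with $\alpha=1/8$.

\smallskip
\noindent\textit{Step 3. A family of comparison functions.}
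For $\vartheta\in\{1,\theta\}$, $B\geq4$, and $B',\Gamma\geq0$, consider
\[
\Phi:=\pm\log\frac G{\kappa U^\vartheta}-Bu-B'(t-T_0)-\Gamma U.
\]
Once $B$ is chosen, we shrink $\cN$ so that $Bu\leq1/2$. We have
\[
\Phi_s=\pm(\chi+\vartheta\Pi)-Bu\Bigl(\chi-\frac uv\Bigr)+\Gamma U\Pi.
\]
On the inner boundary, \eqref{eq:edge} gives $v\Phi_s\geq u^2-\vartheta v\Pi$. This is positive if $T_0$ is close to $T$, independently of $B'$ and $\Gamma$. Hence $\Phi$ has no maximum there.

Let $M_0\geq0$. At a point where $\Phi_s=0$ and $\Gamma U\leq M_0$, we have $|\chi|\leq C\Pi+u/v$, and \eqref{eq:sharp} gives
\begin{equation}\label{eq:DPhi}
\cD\Phi\leq\pm(\chi^2-\vartheta\Pi^2)+C\frac{u\Pi}v+(C-2nB)\frac u{v^2}-B'.
\end{equation}
Here $C$ depends on $M_0$, but not on $B$, $B'$, or $\Gamma$.

\smallskip
\noindent\textit{Step 4. Boundedness of the ratios.}
Take the plus sign, $\vartheta=1$, and $\Gamma=0$. At a critical point, $\chi+\Pi=Bu(\chi-u/v)$, so $\chi^2-\Pi^2\leq CBu\Pi^2+Cu/v^2$. For large $B$, inequality \eqref{eq:DPhi} becomes
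\[
\cD\Phi\leq Bu\,(C\Pi^2-v^{-2})-B'.
\]
Lemma~\ref{lem:crude} gives $\Pi\leq C(Uv)^{-1/8}$ and $u\leq CU^{7/8}v^{-9/8}$. If the bracket above is positive, then $U\leq Cv^7$, and hence $u\Pi^2\leq CU^{5/8}v^{-11/8}\leq Cv^3\leq C$. Thus $\cD\Phi<0$ at critical points when $B'$ is large. Using \eqref{eq:infty} at spatial infinity, we conclude that $\Phi$ is bounded above. Hence $\Pi\leq C$ on $\cN$.

Now take $\vartheta=\theta$ and either sign. Since $\Pi$ and $v$ are bounded, \eqref{eq:DPhi} reduces to
\[
\cD\Phi\leq C+(C-2nB)\frac u{v^2}-B'.
\]
For each $M_0$, we can therefore fix $B,B'$ such that $\cD\Phi<0$ at all critical points with $\Gamma U\leq M_0$. Using this with $\Gamma=0$, together with \eqref{eq:infty}, we find a constant $M_0$ such that
\begin{equation}\label{eq:M0}
\Bigl|\log\frac G{\kappa U^\theta}\Bigr|\leq M_0\qquad\text{on }\cN.
\end{equation}

\smallskip
\noindent\textit{Step 5. The sharp constant.}
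Fix $B,B'$ for this value of $M_0$, and let $\eta>0$ be small. Shrink $\cN$ so that $Bu\leq\eta$, $B'(T-T_0)\leq\eta$, and \eqref{eq:edge} holds. By \eqref{eq:infty} and \eqref{eq:M0}, we can then choose $\Gamma$ so large that $\Phi\leq\eta$ at time $T_0$, for both signs.

Wherever $\Phi>\eta$, estimate \eqref{eq:M0} forces $\Gamma U\leq M_0$. Also $\limsup\Phi\leq0$ at spatial infinity. The maximum principle gives $\Phi\leq\eta$ on $\cN$, so
\[
\Bigl|\log\frac G{\kappa U^\theta}\Bigr|\leq3\eta+\Gamma U.
\]
Evaluate this on the inner boundary, where $U\sim4n(T-t)$ and $|G\sqrt\cR-4n|\leq\eta$. Letting $t\to T$ and then $\eta\to0$, we obtain
\[
4n\,\cR^{-1/2}\sim\kappa\bigl(4n(T-t)\bigr)^\theta.
\]
Since $4n=2N-4$, this is the stated formula for $\cR$. The formula for $\log\sup|\Rm|$ follows from \eqref{eq:law}.
\end{proof}

\appendix
\section{Evolution equations, comparison, and a priori bounds}\label{app:eq}

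The flow exists by \cite{Shi} and is unique by \cite{CZ}. It therefore remains invariant under $U(m)$ and complex conjugation, and keeps the form \eqref{eq:metric}.

\subsection{Derivation of the lifted system}

On radial functions, $\Delta=\partial_s^2+(p/a+2nq/b)\partial_s$. The Ricci flow reads
\begin{equation}\label{eq:logs}
\begin{gathered}
(\partial_t-\Delta)\log a=-\frac{2nQ^2}{b^2},\qquad
(\partial_t-\Delta)\log b=-\frac{2m-2Q^2}{b^2},\\
(\partial_t-\Delta)\log Q=\frac{2mP}{b^2},\qquad
[\partial_t,\partial_s]=-\Bigl(\frac{p_s}a+\frac{2nq_s}b\Bigr)\partial_s.
\end{gathered}
\end{equation}
The second equation gives \eqref{eq:boxb}. Let $L_1:=\partial_t-\Delta+2(p/a)\partial_s$ and $L_2:=\partial_t-\Delta+2(q/b)\partial_s$. Differentiation and the chain rule give
\begin{equation}\label{eq:L1}
\begin{aligned}
b^2L_1p&=2nQ^2\bigl(4Q^2\sigma-(3+\sigma^2)p\bigr),\\
b^2L_1Q^2&=4Q^2\bigl(mP+\sigma(p-Q^2\sigma)\bigr),\qquad b^2L_1a^2=-4nQ^2a^2,
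\end{aligned}
\end{equation}
and
\begin{equation}\label{eq:L2}
\begin{aligned}
b^2L_2q&=2mq+4Qp-6Q^2q-p^2q/Q^2-(2n-1)q^3,\\
b^2L_2Q&=Q\bigl(2mP+4p\sigma-3q^2-p^2/Q^2\bigr),\\
b^2L_2(ab)&=ab\bigl(q^2-p^2/Q^2-2m-2(n-1)Q^2\bigr).
\end{aligned}
\end{equation}
Taking linear combinations, we find
\begin{align*}
b^2L_1X&=-4nQ^2X+2n(p+2Q^2)Y^2,\\
b^2L_2Y&=Y\bigl(2mP-4p-p^2/Q^2+(4-2n)Qq-(2n-1)q^2\bigr).
\end{align*}
For $L=L_1,L_2$ and $w=f/h$, one has $Lw-2(h_s/h)w_s=(Lf-wLh)/h$. Applied to $X/a^2$, this gives the first equation of \eqref{eq:system}. Applied to $Y/(ab)$, it gives the second one, because
\[
4(m-p)-4Q^2+(4-2n)Qq-2nq^2=4X+(6n-4)QY-2nY^2.
\]
Applied to $Y/Q=1-\sigma$, it gives
\begin{equation}\label{eq:sigma}
\sigma_t=\sigma_{ss}+\Bigl(\frac{3p}a+\frac{(2n-4)q}b\Bigr)\sigma_s+\frac{1-\sigma^2}{b^2}\bigl(4p+(2n-4)Q^2\sigma\bigr).
\end{equation}

The definitions of $W$ and $Z$ also give
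\begin{equation}\label{eq:second}
\frac{p_s}a=-\frac{2nQ_s}b-2pW-aW_s,\qquad
\frac{q_s}b=\frac{Q_s}b-(p+Qq)Z-aZ_s,
\end{equation}
where $bQ_s=p-Qq$. Integrating $p_s/a+2nq_s/b$ in $s$ yields \eqref{eq:dist}. At $s=0$ one has
\[
b_t=2q_s-\frac{2m}b,\qquad R=-\frac{2p_s}a-\frac{8nq_s}b+\frac{4nm}{b^2}.
\]
Substituting \eqref{eq:second} yields \eqref{eq:bolt}.

\subsection{Proof of Proposition~\ref{prop:apriori}}

For $m=2$, the preservation of \eqref{eq:class} and the curvature bound are in \cite{App}, as are inequalities of the type used in Step 2 below.

On a compact time interval the curvature is bounded. Hence $a\asymp\min\{s,1\}$, $b\asymp1$, $|p-m|\leq Ca^2$, and $|q|\leq Ca$, so $W$, $Z$, and $\sigma$ are bounded. The maximum principle holds for bounded even functions and for operators $\partial_t-\partial_s^2-(jp/a+j'q/b)\partial_s$ with $j\geq0$. Indeed, $(p/a)f_s=f_{ss}$ at $s=0$, and $e^{Ct}(1+s^2)$ is a barrier at infinity. For $L_1$, where $j=-1$, we use it only when the desired inequality is already known at $s=0$.

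\smallskip
\noindent\textit{Step 1. Signs.}
The inequality $(\partial_t-\Delta)P\geq-4mQ^2P/b^2$ preserves $P\geq0$, and \eqref{eq:system} preserves $Z\geq0$. Equation \eqref{eq:sigma} and the first equation of \eqref{eq:L1} form a linear system for $(p,\sigma)$ with bounded zeroth-order coefficients. Its off-diagonal coefficients can be taken to be $4/b^2$ and $8nQ^4/b^2$, and $p(0,t)=m$. Thus $p,\sigma\geq0$, and $p>0$ for $t>0$ by the strong maximum principle.

By \eqref{eq:logs}, $b^2\leq\sup b^2(\cdot,0)-4nt$, so $T<+\infty$. Finally, $\Box W\geq0$ gives $W\geq-C$, and hence $p\leq C$, up to time $T$.

\smallskip
\noindent\textit{Step 2. Scale-invariant bounds.}
Choose $\gamma\geq3m$ such that $S:=p+\gamma Q^2-m\geq0$ initially. Note that $S=0$ at $s=0$. Where $S<0$, we have $p<m$ and $\gamma Q^2<m$, so \eqref{eq:L1} gives
\[
b^2L_1S\geq Q^2(4\gamma m-8nm-4m^2-4m)\geq0.
\]
Hence $S\geq0$ for all times, and $W\leq\gamma b^{-2}$. Since $b^2Z=1-\sigma\leq1$, this proves (a).

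Let $Q_0:=(\gamma+1)^{-1/2}<1/2$. Where $Q\leq Q_0$, the inequality $S\geq0$ gives $p\geq bQ_s\geq1$. Thus $\{Q\leq Q_0\}$ is an interval starting at $s=0$. On it, $s\leq a\leq Q_0b\leq Q_0(\eps+s)$, so $s<\eps$. This proves (b). Using $|p-m|\leq Cs^2/\eps^2$ on this interval, and $Q_0b\leq a\leq Cs$ outside it, we also get
\begin{equation}\label{eq:drift}
|p/a-1/s|\leq C/b.
\end{equation}

\smallskip
\noindent\textit{Step 3. Curvature.}
The components of $\Rm$ are linear combinations of $p_s/a$, $q_s/b$, $Q_s/b$, $pq/(ab)$, $q^2/b^2$, $Q^2/b^2$, and $1/b^2$. By (a) and \eqref{eq:second},
\begin{equation}\label{eq:Rm}
|\Rm|\leq Cb^{-2}+Cb\bigl(|W_s|+|Z_s|\bigr).
\end{equation}
Let $D$ be the supremum of $b^2|\Rm|$ on $M\times[0,t_1]$, and suppose that $D$ is large. Pick a point where $b^2|\Rm|\geq D/2$, necessarily at a time after $T/2$, and rescale so that $b=\sqrt D$ there. Since $|\partial_tb^2|\leq CD$ and $q\leq1$, we have $b\asymp\sqrt D$ and $|\Rm|\leq C$ on a backward parabolic neighborhood of fixed size.

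Use time-dependent arclength as a coordinate, measured from the zero section if it is nearby and from the chosen orbit otherwise. By \eqref{eq:drift}, $\Box$ becomes the radial heat operator of $\R^4$, or the heat operator of $\R$, plus a bounded drift. As $F\leq C/D$, the interior gradient estimate and \eqref{eq:quad} give $|W_s|+|Z_s|\leq C/D$ at the chosen point. Then \eqref{eq:Rm} reads $1/2\leq CD^{-1/2}$. Thus $D$ is bounded independently of $t_1$.

This gives $|\partial_tb^2|\leq C$, and Shi's local estimates give the bounds on $\nabla^j\Rm$. The zero section is totally geodesic with metric $\eps^2g_{FS}$, so $\sup|\Rm|\asymp\eps^{-2}$. Finally, $\eps$ is nonincreasing by \eqref{eq:bolt}, and it tends to zero because $T$ is maximal. \qed

\subsection{The volume radius}\label{app:neck}

Put $\ell:=\log Q$. Then $v=bQ^{1/(N-1)}$, $\Delta=\partial_s^2+(N-1)(u/v)\partial_s$, and
\[
\frac pa=\frac uv+\frac{2n\ell_s}{N-1},\qquad
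\frac qb=\frac uv-\frac{\ell_s}{N-1},\qquad
\frac{p_s}a+\frac{2nq_s}b=(N-1)\frac{u_s}v+\frac{2n\ell_s^2}{N-1}.
\]
Since $p,q\geq0$, we have $|\ell_s|\leq(N-1)u/v$. By \eqref{eq:logs},
\[
v_t=v_{ss}+\frac{(N-2)u^2-\mu}v,\qquad \mu:=\frac{2n}{N-1}\,Q^{2/(N-1)}(N-Q^2).
\]
The derivative $d\mu/d\ell$ is a constant multiple of $Q^{2/(N-1)}P$. Hence $\mu=2n+O(P^2)$ and $|\mu_s|\leq CPu/v$. Differentiating the equation for $v$, we obtain
\begin{equation}\label{eq:u}
u_t=u_{ss}+(N-3)\frac uvu_s+\frac u{v^2}\bigl(2n+O(u^2+P)\bigr).
\end{equation}

For $t>0$, the functions $a$ and $b$ are monotone and bounded, with bounded derivatives of all orders. These derivatives therefore vanish at infinity, and
\begin{equation}\label{eq:vinf}
(v_\infty^2)'=-2\mu_\infty .
\end{equation}
The convergence $v\to v_\infty$ is uniform on compact time intervals, by Dini's theorem. Equations \eqref{eq:neck} now follow from the chain rule.

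\section{Ancient solutions and the Bryant soliton}\label{app:known}

We use the following three results.

\begin{theorem}\label{thm:known}
\leavevmode
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=2.4em]
\item \textup{(Naber \cite{Naber}; Enders--M\"uller--Topping \cite{EMT})} Let $g(t)$ be a complete Ricci flow with $|\Rm|\leq C/(T-t)$, and let $\lambda_i\to+\infty$. The flows $\lambda_ig(T+t/\lambda_i)$, based at a fixed point, subconverge to a gradient shrinking soliton, with $\Ric+\nabla^2f=g/2$ at $t=-1$.
\item \textup{(Hamilton \cite{Ham})} Consider a complete Ricci flow on $(t_0,0]$ whose curvature operator is nonnegative and bounded on compact time intervals. Then $(t-t_0)R(x,t)$ is nondecreasing in $t$. If $t_0=-\infty$, then $R(x,t)$ is nondecreasing in $t$.
\item \textup{(Li--Zhang \cite{LZ}, extending Brendle \cite{Bre})} A complete noncompact rotationally symmetric ancient Ricci flow that is noncollapsed at all scales and has bounded positive curvature operator is the Bryant soliton, up to scaling.
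\end{enumerate}
\end{theorem}

The Bryant soliton is the rotationally symmetric steady gradient soliton $ds^2+b^2g_{S^{N-1}}$ with positive curvature. On it, $b\to+\infty$, and $q=b_s$ decreases from $1$ to $0$. As a function of $b$, $q^2$ has an asymptotic expansion $c_1b^{-2}+c_2b^{-4}+\cdots$ with $c_1>0$, which may be differentiated term by term; see \cite{Bry} and \cite[Appendix B]{AIK1}.

Let $R_0$ be the scalar curvature at the vertex and $f$ the soliton potential. Then $R+|\nabla f|^2=R_0$ and $\partial_tb^2=-2bq|\nabla f|$. At infinity, $R\to0$ and $\partial_tb^2=2bq_s-4n(1-q^2)\to-4n$. Consequently,
\begin{equation}\label{eq:bryant}
2bq\sqrt{R_0}\to4n,\qquad (\log bq)_s=O(q^3/b)\qquad\text{as }b\to+\infty.
\end{equation}

\end{document}
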